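\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\y{\mathbf{y}}
\def\z{\mathbf{z}}
\def\norm#1{\|#1\|}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Smooth Intersective Polynomials in Difference Sets and Generalized Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B30, 11J54}

\begin{abstract}
We show that if $h$ is an intersective polynomial of degree $\ell\geq 2$, in any number of variables, with no singular zero, then a subset of $[1,N]$ whose differences avoid the nonzero values of $h$ has $O(N^{1-1/\ell^3+\epsilon})$ elements. In one variable and degree at least four, under a mild condition on $h'$, we reach the full exponent given by the inequalities of Weyl and Vinogradov. This yields bounds for symmetric generalized arithmetic progressions with an exponent independent of the dimension. The main tool is a large sieve inequality restricted to a set that does not concentrate in any residue class.
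\end{abstract}
\maketitle
\setlength{\parskip}{5pt}

\section{Introduction}

If $p$ is a prime between $2\sqrt N$ and $4\sqrt N$, then no two multiples of $p$ in $[1,N]:=\{1,\dots,N\}$ differ by a nonzero number of the form $n^2-1$. It is easy to see that no arithmetic progression with this property is much larger. The problem becomes difficult once we allow several common differences.

\begin{definition}
A \textit{symmetric generalized arithmetic progression (GAP)} of dimension $k$ is a set
$$A=\{x_1d_1+\cdots+x_kd_k \ : \ x_i\in\Z,\ |x_i|\leq L_i\},\qquad d_i,L_i\in\N.$$
\end{definition}

Croot, Lyall and Rice \cite{CLR} bounded the size of symmetric GAPs that avoid the values of a polynomial, and proposed them as a tractable model for difference sets. For $h\in\Z[x_1,\dots,x_s]$, let $D(h,N)$ be the largest size of a set $A\subseteq[1,N]$ with $(A-A)\cap h(\Z^s)\subseteq\{0\}$. We show that, for a large class of polynomials, arbitrary difference sets obey the bound that Weyl sums give for two-dimensional GAPs. Here is the result for the standard example of a polynomial with a root modulo every integer but no rational root.

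\begin{theorem}\label{model}
If $h(x)=(x^3-19)(x^2+x+1)$, then $D(h,N)\ll_\epsilon N^{79/80+\epsilon}$.
\end{theorem}

The saving $1/80$ is Weyl's exponent $1/16$ for a quintic sum of length $N^{1/5}$, with no further loss.

\noindent\textit{Notational Remark.} We write $e(x)=e^{2\pi ix}$, and $\norm{x}$ is the distance from $x$ to $\Z$. The functions $\tau$ and $\omega$ count divisors and distinct prime factors, and $\E$ denotes the mean of a periodic function. Statements involving $\epsilon$ hold for every $\epsilon>0$. In the proofs, implied constants may always depend on $h$ and $\epsilon$.

\subsection{Main Results}

\begin{definition}
A polynomial $h\in\Z[x_1,\dots,x_s]$ is \textit{intersective} if it has a zero modulo every $q\in\N$. It is \textit{smooth} if $h$ and its partial derivatives have no common zero in $\C^s$.
\end{definition}

Intersectivity is necessary for $D(h,N)=o(N)$. In one variable, smooth means that $h$ has no repeated root.

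\subsubsection{One variable}
We put
$$J_\ell=\min\{2^{\ell-1},\ell(\ell-1)\}.$$

\begin{theorem}\label{main1}
Let $h\in\Z[x]$ be smooth and intersective of degree $\ell\geq2$. Suppose every root of $h'$ has multiplicity less than $m$, and let $J=\max\{J_\ell,m\ell\}$. Then
$$D(h,N)\ll_{h,\epsilon}N^{1-\frac{1}{\ell J}+\epsilon}.$$
\end{theorem}

One can take $J=J_\ell$ if $\ell\geq4$ and $h'$ has distinct roots, and also if $\ell\geq6$ and $h$ is not of the form $a(x-b)^\ell+c$. For quadratics such as $x^2-1$ and $x^2+x$ the bound is $N^{7/8+\epsilon}$. For the quintic in Theorem \ref{model}, a triple root of $h'$ would be a rational root of $h'''=60x^2+24x+6$, so we may take $m=3$ and $J=16$.

\subsubsection{Several variables}
Here we need no hypothesis on the form of highest degree.

\begin{theorem}\label{main2}
If $h\in\Z[x_1,\dots,x_s]$ is smooth and intersective of degree $\ell\geq2$, then
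$$D(h,N)\ll_{h,\epsilon}N^{1-\frac1{\ell^3}+\epsilon}.$$
\end{theorem}

\subsubsection{Progressions and Bohr sets}
For a symmetric GAP of dimension $k$, the power saving in \cite{CLR} is $\ell^{-1}(2^{\ell+2}+1)^{1-k}$, and a saving $c^\ell/k$ is predicted there. For smooth polynomials more is true.

\begin{corollary}\label{cor}
Let $h$ and $J$ be as in Theorem \ref{main1}.

\noindent\textnormal{(a)} If $A\subseteq[-N,N]$ is a symmetric GAP of dimension $k$ with $A\cap h(\Z)\subseteq\{0\}$, then
$$|A|\ll_{h,\epsilon}2^kN^{1-\frac1{\ell J}+\epsilon}.$$

\noindent\textnormal{(b)} If $X$ is large in terms of $h$ and $\alpha_1,\dots,\alpha_k\in\R$, then some integer $n$ with $|n|\leq X$ and $h(n)\neq0$ satisfies
$$\max_j\norm{\alpha_jh(n)}\ll_{h,\epsilon}X^{-(1/J-\epsilon)/k}.$$
\end{corollary}

Our upper bounds do not cover $h(x)=x^2$, and we do not treat prime inputs. In Section \ref{remarks} we explain what fails for squares, and we construct two-dimensional GAPs without nonzero squares that are larger than $\sqrt N(\log N)^C$ for every $C$.

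\subsection{Earlier Work on Difference Sets}
The quantitative theory began with S\'ark\"ozy \cite{Sark} and was extended to all intersective polynomials in one variable by Lucier \cite{Lucier}. Following Bloom and Maynard \cite{BM}, Green and Sawhney \cite{GS} proved $D(x^2,N)\ll N\exp(-c\sqrt{\log N})$; see \cite{Adajar} and \cite{FL} for an extension and an improvement. Power savings are very recent, and the results closest to ours are the following.

\begin{thmA}[OpenAI \cite{OAI1}, \cite{OAI2}]
For each $\ell\geq2$ there is $c_\ell>0$ such that $D(h,N)\ll_hN^{1-c_\ell}$ for every intersective $h\in\Z[x]$ of degree $\ell$.
\end{thmA}

\begin{thmB}[Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR}]
We have $D(x^3,N)\ll_\epsilon N^{59/60+\epsilon}$.
\end{thmB}

The exponents in Theorem A are extremely small: according to \cite{FLMMR}, its proof gives a value of $c_3$ below $(1201!)^{-48001}$. In several variables, Doyle and Rice \cite{DR} obtained bounds of the shape $N\exp(-c(\log N)^{\mu})$ for a broad class of polynomials. Power savings are known for special forms (see for example \cite{KLMS}), and they follow from Theorem A when $h$ has an integer zero. We know of no earlier power saving in the generality of Theorem \ref{main2}.

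We use neither Theorem A nor Theorem B, but we borrow several ideas. We count values of $h$ with a weight whose exponential sums are nonnegative near rationals of small denominator. Weights of this kind were used by Green \cite{Green} for shifted primes and, building on \cite{MR}, in \cite{FLMMR} for cubes. In particular, \cite{FLMMR} places extra mass at a root, truncates a product of local weights, and uses the same real weight as we do. There the local sums are real because $x^3$ is odd. We make them real by averaging over the curve $h(x)+h(x')=0$.

To avoid a loss in the exponent, we arrange positivity only for denominators up to a tiny power of $N$. The other major arcs are handled by Lemma \ref{sieve}. This is a relative of the arithmetic level-$d$ inequality of \cite{GS}, which is based on \cite{KLM}, and of the energy estimate of \cite{BM}. It uses moments of bounded order only, so it applies to sets of polynomially small density.

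\subsection{Comparison with Diophantine Approximation}
For a general real polynomial $f$ of degree $\ell$ with $f(0)=0$, the best bound for $\min_{1\leq n\leq X}\norm{f(n)}$ that we know of in the literature is $X^{-1/J_\ell+\epsilon}$ (\cite{Baker}, \cite{Hu}). When $J=J_\ell$, Corollary \ref{cor}(b) with $k=1$ recovers this exponent for $f=\alpha h$. Any improvement of Theorem \ref{main1} in that case would therefore go beyond it. For $k$ polynomials without constant term, Maynard \cite{Maynard} obtained an exponent $c(\ell)/k$, and Lau \cite{Lau} improved the dependence on $\ell$. For multiples of $h$, Corollary \ref{cor}(b) shows that passing from one polynomial to $k$ costs only the necessary factor $1/k$.

\section{Preliminaries}

\subsection{Fourier Analysis and the Large Sieve}
For a finite set $B\subseteq\Z$ we write $\widehat B(\alpha)=\sum_{x\in B}e(\alpha x)$. A function on $\Z$ has \textit{level} $Q$ if it is of the form
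$$F=\sum_{q\leq Q}F_q,\qquad F_q(x)=\sideset{}{^*}\sum_{a \bmod q}c_{a/q}\,e(ax/q),$$
where the star restricts the sum to $(a,q)=1$. We put $\norm F_2^2=\sum|c_{a/q}|^2=\E|F|^2$. The large sieve inequality (Chapter 7 of \cite{IK}) says that on any interval $I$ of $M$ integers,
\begin{equation}\label{LS}
\sum_{x\in I}|F(x)|^2\leq(M+Q^2)\norm F_2^2 .
\end{equation}

\subsection{Exponential Sum Estimates}
The exponent in our theorems comes from the following inverse form of Weyl's inequality.

\begin{lemma}[Theorem 5.1 in \cite{Baker}, Corollary 1.4 in \cite{Hu}]\label{weyl}
Let $\ell\geq2$ and $\eta>0$, and let $X$ be large in terms of $\ell$ and $\eta$. If
$$\Big|\sum_{n=1}^Xe(\alpha_1n+\cdots+\alpha_\ell n^\ell)\Big|\geq \frac XH,\qquad 1\leq H< X^{1/J_\ell-\eta},$$
then there is a positive integer $q\ll_{\ell,\eta}H^\ell X^\eta$ with $\norm{q\alpha_j}\ll_{\ell,\eta}H^\ell X^{\eta-j}$ for $1\leq j\leq\ell$.
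\end{lemma}

\noindent The preprint \cite{Hu} is needed only for $\ell\geq6$. We also use two estimates for complete sums.

\begin{lemma}[Weil for $j=1$, Cochrane and Zheng \cite{CZ} for $j\geq2$]\label{complete}
Let $p>\ell\geq2$ be prime, and let $f\in\Z[x]$ have degree $\ell$ and leading coefficient prime to $p$. If every root of $f'$ in $\overline{\F}_p$ has multiplicity less than $m$, then $|\E\, e(f(x)/p^j)|\leq\ell p^{-j/m}$ for all $j\geq1$.
\end{lemma}

\begin{lemma}[Weil, Bombieri \cite{Bomb}]\label{curve}
Let $p>\ell^2$ be prime, let $\mathcal C$ be an absolutely irreducible affine plane curve over $\F_p$ of degree at most $\ell$, and let $f$ be a polynomial over $\F_p$ of degree at most $\ell$ that is not constant on $\mathcal C$. Then
$$|\mathcal C(\F_p)|=p+O_\ell(\sqrt p)\qquad\text{and}\qquad\sum_{P\in\mathcal C(\F_p)}e(f(P)/p)\ll_\ell\sqrt p.$$
\end{lemma}

\subsection{Local Zeros}\label{local}
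We prove Theorems \ref{main1} and \ref{main2} together. From now on $h$ is smooth and intersective of degree $\ell\geq2$. For Theorem \ref{main2} we take $m=\ell$, so that $J=\max\{J_\ell,m\ell\}=\ell^2$.

The leading form of $h$ is nonzero at some primitive vector. After a change of variables in $GL_s(\Z)$, and possibly a change of sign, we may therefore write $h=h(x,\y)$, where $\y$ has $s-1$ coordinates and $x^\ell$ has coefficient $c\geq1$. These changes do not affect $D(h,N)$. If $s=1$, the variable $\y$ is absent.

\begin{lemma}\label{zeros}
For each prime $p$ there is a zero $\z_p\in\Z_p^s$ of $h$ such that $v_p:=\ord_p\partial_xh(\z_p)$ is finite. These zeros can be chosen with $v_p=0$ for all large $p$.
\end{lemma}

\begin{proof}
By compactness, $h$ has a zero in each $\Z_p^s$. By the Nullstellensatz, $h$ and its partial derivatives generate an ideal containing a nonzero integer. Thus all these zeros are nonsingular, and for large $p$ so are their reductions. Since $h$ has no repeated factor, the resultant $R(\y)$ of $h$ and $\partial_xh$ with respect to $x$ is nonzero. This settles the case $s=1$.

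Let $s\geq2$. The common zeros of $h$ and $\partial_xh$ lie in the variety $h=R=0$. This has dimension at most $s-2$, and has $O(p^{s-2})$ points over $\F_p$ for large $p$. By the implicit function theorem, the zeros of $h$ near a nonsingular zero in $\Z_p^s$ project onto a set with interior in some coordinate hyperplane, so they do not all lie in this variety. For large $p$, the unique geometric component of $h=0$ through a nonsingular $\F_p$-point is defined over $\F_p$. By the Lang--Weil theorem \cite{LW} it has $p^{s-1}+O(p^{s-3/2})$ points. One of these has $\partial_xh\neq0$, and Hensel's lemma lifts it.
\end{proof}

We fix a large $p_0=p_0(h)\geq\max\{c,\ell^2\}$. For $p>p_0$ we then have $v_p=0$, and for every integer vector $\y$ the roots of $\partial_xh(\cdot,\y)$ in $\overline{\F}_p$ have multiplicity less than $m$. The last assertion is automatic if $m\geq\ell$, and for $s=1$ it holds because distinct roots of $h'$ stay distinct modulo large primes. Finally we set
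$$d_0=\prod_{p\leq p_0}p^{v_p+1}.$$

\section{Difference Sets}

Fix $0<\epsilon<1/2$ and put
$$\kappa=(1-\epsilon)/m<1/2.$$
The theorems follow from two lemmas. The first limits the Fourier mass that a well-distributed set can have near rationals.

\begin{lemma}\label{sieve}
Let $B\subseteq[1,M]$ have size $M/\Delta$, where $\Delta^{4/\kappa}\leq M$. Suppose that for each $t\leq\sqrt M$, every residue class modulo $t$ contains at most $t^{\kappa-1}|B|$ elements of $B$. Then for $1\leq Q\leq\sqrt M$, $\beta\in\R$ and $\eta>0$,
$$\sum_{q\leq Q}\ \sideset{}{^*}\sum_{a\bmod q}|\widehat B(a/q+\beta)|^2\ll_\eta M^\eta Q^\kappa|B|^2.$$
\end{lemma}

\noindent The second supplies an exponential sum over values of $h$ whose real part is nearly nonnegative.

\begin{lemma}\label{weight}
There is $\gamma=\gamma(h,\epsilon)>0$ with the following property. Let $M$ be large, let $d$ be a multiple of $d_0$, let $\Delta\geq1$, and suppose that $X=(M/d^{\ell-1})^{1/\ell}$ satisfies
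\begin{equation}\label{hyp}
\Delta\leq X^{(1-\epsilon)/J},\qquad d^{\ell-1}\Delta^{\ell+1}\leq X^{1-\epsilon/2}.
\end{equation}
Then there is a finite linear combination $S(\alpha)$ of the functions $e(n\alpha)$ with $n\geq1$ and $dn\in h(\Z^s)$ such that, for all $\alpha\in\R$,
\begin{equation}\label{lower}
\re S(\alpha)\geq\frac45\,1_{\norm\alpha\leq\frac1{4M}}-\frac1{10\Delta}-M^{-\gamma}\sum_{q\leq\sqrt M}\ \sideset{}{^*}\sum_{a\bmod q}\frac{q^{-\kappa}}{1+M\norm{\alpha-a/q}}.
\end{equation}
\end{lemma}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
Put $\sigma=(1-\epsilon)^2/J$ and $X_0=N^{1/\ell}$. Suppose that $N$ is large and that $A\subseteq[1,N]$ satisfies
$$(A-A)\cap h(\Z^s)\subseteq\{0\},\qquad |A|\geq NX_0^{-\sigma}.$$
Since $\epsilon$ is arbitrary, it suffices to reach a contradiction.

Among all $1\leq r\leq d\leq N$ with $d_0\mid d$, choose a pair maximizing $d^{1-\kappa}|A\cap(r+d\Z)|$. Let
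$$M=\lceil N/d\rceil,\qquad B=\{x\in[1,M]:r+d(x-1)\in A\},\qquad\Delta=M/|B|,$$
and note that $X=(M/d^{\ell-1})^{1/\ell}\asymp X_0/d$. Comparison with the most popular class modulo $d_0$ gives
\begin{equation}\label{size}
d^\kappa\Delta\ll X_0^\sigma .
\end{equation}
Since $J\geq m\ell$, we have $\ell\sigma/\kappa\leq1-\epsilon$. Raising (\ref{size}) to the power $\ell/\kappa$ shows that $d\ll X_0^{1/2}$, so $X$ and $M$ are large, and that
$$d^{\ell-1}\Delta^{\ell/\kappa}\ll XX_0^{-\epsilon}\ll X^{1-\epsilon}.$$
As $\ell/\kappa\geq\ell+1$, this gives the second condition in (\ref{hyp}). It also gives $\Delta^{4/\kappa}\leq X^{4/\ell}\leq X^\ell\leq M$. As $\kappa\geq\sigma$, (\ref{size}) implies $\Delta\ll X^\sigma$, which gives the first condition in (\ref{hyp}). Finally, if $t\leq\sqrt M$ then $dt\leq N$, so by maximality each class modulo $t$ contains at most $t^{\kappa-1}|B|$ elements of $B$. Both lemmas therefore apply.

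No frequency of $S$ lies in $B-B$, so $\int_0^1|\widehat B(\alpha)|^2S(\alpha)\,d\alpha=0$. If $\norm\alpha\leq1/(4M)$, the terms of $\widehat B(\alpha)$ lie in an arc of length $\pi/2$, so $|\widehat B(\alpha)|^2\geq|B|^2/2$. We multiply (\ref{lower}) by $|\widehat B(\alpha)|^2$ and integrate, applying Lemma \ref{sieve} with $\eta=\gamma/2$ to dyadic ranges of $q$. Since $\int_0^1(1+M\norm\beta)^{-1}d\beta\ll(\log M)/M$, we obtain
$$0\geq\frac{|B|^2}{M}\Big(\frac15-\frac1{10}-O\big(M^{-\gamma/2}\log^2M\big)\Big),$$
which is false for large $N$. \qed

\subsection{Proof of Corollary \ref{cor}}
For (a), let $A^+=\{x_1d_1+\cdots+x_kd_k:0\leq x_i\leq L_i\}\subseteq[0,N]$. Then $A^+-A^+=A$, and $A$ is a union of $2^k$ translates of $A^+$. Hence $|A|\leq2^kD(h,N+1)$.

For (b), choose $N\asymp X^\ell$ so that $|h(n)|<N$ implies $|n|\leq X$. Let $K\geq1$ be the largest integer with $K^kD(h,N)<N$, so that $1/K\leq2(D(h,N)/N)^{1/k}$. Divide $(\R/\Z)^k$ into $K^k$ equal cubes. One of them contains $(x\alpha_1,\dots,x\alpha_k)$ for more than $D(h,N)$ integers $x\in[1,N]$. Two of these integers differ by some $h(n)\neq0$, and then $\norm{\alpha_jh(n)}\leq1/K$ for all $j$. \qed

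\section{A Restricted Large Sieve}

For finite $B\subseteq\Z$, let $L(B,Q)$ be the least constant such that
$$\sum_{x\in B}|F(x)|^2\leq L(B,Q)\norm F_2^2$$
for all $F$ of level $Q$, and write $B_{u,r}=\{x\in\Z:r+ux\in B\}$. We deduce Lemma \ref{sieve} by iterating the following inequality, in which an empty maximum is zero.

\begin{lemma}\label{step}
Suppose $B$ lies in an interval of $M$ integers. For $n\in\N$, $Q,Z\geq1$ and $\eta>0$,
$$L(B,Q)\ll_{n,\eta}Q^\eta\Big(Z^{2n}|B|^{1-1/n}(M+Q^{2n})^{1/n}+\max_{Z<u\leq Q}\ \max_r\ uL(B_{u,r},Q/u)\Big).$$
\end{lemma}

\subsection{Proof of Lemma \ref{sieve}}
Fix an integer $n_0\geq\max\{2,4/\eta\}$ and put $Z=M^{1/n_0^2}$. For $1\leq t\leq Q$ let
$$\Lambda(t)=t\max_rL(B_{t,r},Q/t),\qquad R=Q/t.$$
The set $B_{t,r}$ lies in an interval of at most $2M/t$ integers. By hypothesis, for every $n\geq1$,
\begin{equation}\label{first}
t\,|B_{t,r}|^{1-1/n}(M/t+R^{2n})^{1/n}\leq t^\kappa|B|\,(\Delta t^{-\kappa})^{1/n}\,(1+tR^{2n}/M)^{1/n}.
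\end{equation}
Let $n$ be the least integer in $[1,n_0]$ with $tR^n\geq\Delta^{1/\kappa}$, or $n=n_0$ if there is none. In either case $(\Delta t^{-\kappa})^{1/n}\leq R^\kappa M^{1/n_0}$. We also have $tR^{2n}\leq M$. Indeed, for $n=1$ this follows from $Q^2\leq M$, while for $n\geq2$,
$$tR^{2n}\leq(tR^{n-1})^4\leq\Delta^{4/\kappa}\leq M.$$
Thus (\ref{first}) is at most $2M^{1/n_0}Q^\kappa|B|$. Since $(B_{t,r})_{u,r'}=B_{tu,r+tr'}$, Lemma \ref{step} gives
$$\Lambda(t)\ll_{n_0}M^{1/n_0^3}\Big(M^{3/n_0}Q^\kappa|B|+\max_{Z<u\leq Q/t}\Lambda(tu)\Big).$$
Each application multiplies $t$ by more than $Z$, so the recursion ends within $n_0^2$ steps. Therefore
$$L(B,Q)=\Lambda(1)\ll_{n_0}M^{4/n_0}Q^\kappa|B|.$$
Now let $F$ have level $Q$ and coefficients $c_{a/q}=\overline{\widehat B(a/q+\beta)}$. By Cauchy--Schwarz,
$$\norm F_2^2=\sum_{x\in B}F(x)e(\beta x)\leq\big(|B|L(B,Q)\big)^{1/2}\norm F_2,$$
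and the lemma follows. \qed

\subsection{Proof of Lemma \ref{step}}
The case $n=1$ is (\ref{LS}), so let $n\geq2$. In this proof constants may depend on $n$ and $\eta$, and we use the divisor bound freely. Given $F=\sum_{q\leq Q}F_q$, define
$$\Phi=\sum_{\substack{q_1,\dots,q_n\leq Q\\(q_i,q_j)\leq Z\ (i<j)}}F_{q_1}\cdots F_{q_n},\qquad P_u=\sum_{u\mid q}F_q,\qquad V=\Big(\sum_{Z<u\leq Q}|P_u|^2\Big)^{1/2}.$$
We first show that, at every integer,
\begin{equation}\label{point}
|F|^2\ll|\Phi|^{2/n}+Q^{\eta/2}V^2.
\end{equation}
Let $\lambda(u)=\sum_{v\mid u,\,v\leq Z}\mu(u/v)$. Then $\sum_{u\mid w}\lambda(u)=1_{w\leq Z}$. Also $\lambda(1)=1$, $\lambda(u)=0$ for $1<u\leq Z$, and $|\lambda(u)|\leq\tau(u)$. Using this to detect each condition $(q_i,q_j)\leq Z$, we find
$$\Phi=\sum_{(u_{ij})}\ \prod_{i<j}\lambda(u_{ij})\prod_{i=1}^nP_{u_i},\qquad u_i=\operatorname{lcm}\{u_{ij}:j\neq i\},$$
where each $u_{ij}=u_{ji}$ is either $1$ or an integer in $(Z,Q]$. The term with all $u_{ij}=1$ is $F^n$.

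Consider the terms with $u_{12}>Z$. Every variable $u_{ij}$ occurs in exactly two of the factors $P_{u_i}$. Applying Cauchy--Schwarz to one variable at a time, we bound the sum of $\prod_i|P_{u_i}|$ by the product of the $\ell^2$ norms of the $n$ factors, each taken in its own variables. A given value of $u_i$ arises from at most $\tau(u_i)^{n-1}$ choices of these variables. Up to divisor factors, the norms are thus at most $V$ for $i=1,2$, and at most $|F|+V$ for the other $i$. The same applies to every other pair of indices, so
$$|F^n-\Phi|\ll Q^{\eta/2}V^2(|F|+V)^{n-2}.$$
If $|F|^2$ exceeds a sufficiently large multiple of $Q^{\eta/2}V^2$, this gives $|F^n-\Phi|\leq|F|^n/2$. Hence (\ref{point}) holds.

Next we estimate $\norm\Phi_2$. Suppose a fraction $\xi$ with denominator $w\leq Q^n$ is congruent modulo $1$ to a sum of reduced fractions $\sum a_i/q_i$ occurring in $\Phi$. Put $Q_i=\prod_{j\neq i}q_j$ and $e_i=(q_i,Q_i)\leq Z^{n-1}$. Multiplying the congruence by $wQ_i$ shows that $q_i/e_i$ divides $w$, which leaves at most $Z^{n-1}\tau(w)$ choices for $q_i$. Once all denominators are chosen, multiplying by $Q_i$ determines $a_i$ modulo $q_i/e_i$, which leaves at most $Z^{n-1}$ choices for $a_i$. So $\xi$ has $O(Q^\eta Z^{2n^2})$ representations, and Cauchy--Schwarz gives
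$$\norm\Phi_2^2\ll Q^\eta Z^{2n^2}\norm F_2^{2n}.$$
Since $\Phi$ has level $Q^n$, H\"older's inequality and (\ref{LS}) yield
\begin{equation}\label{generic}
\sum_{x\in B}|\Phi(x)|^{2/n}\ll Q^\eta Z^{2n}|B|^{1-1/n}(M+Q^{2n})^{1/n}\norm F_2^2 .
\end{equation}

Finally, $x\mapsto P_u(r+ux)$ has level $Q/u$, and the average of its squared norm over $r$ modulo $u$ is $\norm{P_u}_2^2$. Splitting $B$ into classes modulo $u$, we get
\begin{equation}\label{struct}
\sum_{x\in B}|P_u(x)|^2\leq u\max_rL(B_{u,r},Q/u)\,\norm{P_u}_2^2 .
\end{equation}
Moreover $\sum_u\norm{P_u}_2^2=\sum_q\tau(q)\norm{F_q}_2^2\ll Q^{\eta/2}\norm F_2^2$. We sum (\ref{point}) over $B$ and insert (\ref{generic}) and (\ref{struct}) to finish. \qed

\section{The Weighted Exponential Sum}

In this section we prove Lemma \ref{weight}. Note that (\ref{hyp}) gives $X^\ell\leq M\leq X^{\ell+1}$. Let $\rho>0$ be small in terms of $h$ and $\epsilon$, and put
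$$\theta=\frac\epsilon{2m},\qquad T=X^\rho,\qquad Q_1=T^{(s+2)/\theta},\qquad U=\lceil T^{s+3}Q_1^2\rceil.$$
Thus $U=X^{O(\rho)}$. Here and below the constant in $O(\rho)$ depends only on $h$ and $\epsilon$.

\subsection{The Auxiliary Polynomial}
We rescale $h$ in the manner of Lucier \cite{Lucier}. Choose an integer vector $\mathbf r\in[0,dd_0)^s$ congruent to $\z_p$ modulo $dd_0\Z_p$ for each $p\mid d$, and set
$$g(x,\y)=\frac1d\,h\big(\mathbf r+(dx,dd_0\y)\big)=\sum_{j=0}^\ell b_j(\y)x^j .$$
This polynomial has integer coefficients, and Taylor's formula gives
\begin{equation}\label{coef}
b_\ell=cd^{\ell-1},\qquad b_j(\y)\ll d^{\ell-1}U^{\ell-j}\quad\text{for }\y\in[1,U]^{s-1}.
\end{equation}
Let $p\mid d$, so that $\ord_pd>v_p$. For every integer vector $\y$ we have $d_0\mid b_0$, $\ord_pb_1=v_p$, and $d\mid b_j$ for $j\geq2$. Hence $p^{-v_p}g(\cdot,\y)$ is congruent modulo $p$ to a polynomial of degree one, and it permutes the residues modulo every power of $p$. Since a prime not dividing $d$ does not divide $b_\ell$, we also see that
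\begin{equation}\label{content}
\gcd(b_1,\dots,b_\ell)\mid d_0 .
\end{equation}
For fixed $\y$, $j\geq1$ and $p\nmid a$, these observations and Lemma \ref{complete} give
\begin{equation}\label{plain}
\E_x\,e(ag/p^j)=1_{j\leq v_p}\quad\text{if }p\mid d,\qquad|\E_x\,e(ag/p^j)|\leq\ell p^{-j/m}\quad\text{if }p\nmid d.
\end{equation}

\subsection{The Arithmetic Weight}

\begin{lemma}\label{localweight}
For each prime $p\nmid d$ there is a function $w_p:\F_p^s\to[0,p^s]$ with mean $1$, supported where $\partial_xg\neq0$, such that
$$0\leq\E\,w_p\,e(ag/p)\ll p^{-1/2}\qquad\text{whenever }p\nmid a.$$
\end{lemma}

\begin{proof}
We have $p>p_0$, so by Lemma \ref{zeros} there is $(x_p,\y_p)\in\F_p^s$ at which $g=0$ and $\partial_xg\neq0$. Let $f=g(\cdot,\y_p)\in\F_p[x]$, which has degree $\ell$. The curve $f(x)+f(x')=0$ has the nonsingular point $(x_p,x_p)$. The unique geometric component $\mathcal C$ through this point is fixed by Frobenius, so it is defined over $\F_p$. Each value of $x$ or $x'$ occurs at no more than $\ell$ points of $\mathcal C$. Therefore $f(x)$ is not constant on $\mathcal C$, and the set $\mathcal C^*$ of $\F_p$-points with $f'(x)f'(x')\neq0$ omits only $O(1)$ points of $\mathcal C(\F_p)$.

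Let $\nu$ be the distribution of a uniformly chosen coordinate of a uniformly chosen point of $\mathcal C^*$. Because $f(x')=-f(x)$ on $\mathcal C$,
$$\sum_{x\in\F_p}\nu(x)e(af(x)/p)=\frac1{|\mathcal C^*|}\re\sum_{(x,x')\in\mathcal C^*}e(af(x)/p).$$
This number is real. As $p_0$ is large, Lemma \ref{curve} bounds its absolute value by $\delta_p=Cp^{-1/2}\leq1$, where $C$ depends only on $\ell$. We may therefore take
$$w_p(x,\y)=p^s\big((1-\delta_p)\nu(x)+\delta_p1_{x=x_p}\big)1_{\y=\y_p},$$
for which the mean in the statement lies in $[0,2\delta_p]$.
\end{proof}

By Hensel's lemma, the condition on the support of $w_p$ implies that
\begin{equation}\label{higher}
\E_x\,w_p(x,\y)\,e(ag(x,\y)/p^j)=0\qquad\text{for all }\y,\ j\geq2\text{ and }p\nmid a.
\end{equation}
We now define
$$W=\sum_{\substack{t\leq T\\(t,d)=1}}\mu^2(t)\prod_{p\mid t}(w_p-1),\qquad G_\y(a/q)=\E_x\,W(x,\y)\,e(ag(x,\y)/q).$$
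The term of $W$ indexed by $t$ has period $t$ and absolute value at most $t^s$. Let $G(a/q)$ be the average of $G_\y(a/q)$ over $\y\in[1,U]^{s-1}$.

\begin{lemma}\label{split}
For reduced fractions $a/q$ we can write $G=G^++G^-$, where
$$G^+(a/q)\geq0,\qquad G^+(0)=1,\qquad G^-(a/q)\ll T^{-\theta}q^{-\kappa}.$$
\end{lemma}

\begin{proof}
Let $G^*(a/q)$ be the mean of $We(ag/q)$ over a full period in all $s$ variables. Each term factors over primes by the Chinese remainder theorem. Since $w_p-1$ has mean zero, only the terms with $t\mid q$ survive. If $q\leq T$, then all of these are present, so
$$G^*(a/q)=\E\,e(ag/q)\prod_{p\mid q,\ p\nmid d}w_p\geq0,$$
because each local factor is nonnegative by (\ref{plain}), Lemma \ref{localweight} and (\ref{higher}). In particular $G^*(0)=1$. For arbitrary $q$, the same three estimates give
$$|G^*(a/q)|\leq C^{\omega(q)}q^{-1/m}\ll q^{-\kappa-\theta},$$
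where $C$ depends only on $h$. We set $G^+(a/q)=G^*(a/q)1_{q\leq T}$.

If $q\leq Q_1$, periodicity in $\y$ shows that $G-G^*\ll T^{s+2}q/U\leq(Tq)^{-1}$, and the bound for $G^-$ follows. If $q>Q_1$, we fix $\y$ and factor the mean over $x$ alone. Let $p^j$ exactly divide $q$. If $p\nmid t$ or $j\geq2$, the local factor at $p$ is $O(p^{-j/m})$ by (\ref{plain}) and (\ref{higher}). If $p\mid t$ and $j=1$, it is at most $p^{s-1}+1\ll p^{s-1/m}$. A prime dividing $t$ but not $q$ contributes at most $p^s$. Summing over $t$, we find
$$G_\y(a/q)\ll T^{s+1}q^{-\kappa-\theta}\leq T^{-1}q^{-\kappa},$$
which completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{weight}}
By (\ref{coef}) there is a constant $C_0$ such that, for $x\geq C_0U$ and $\y\in[1,U]^{s-1}$, the polynomial $g$ and its first two derivatives in $x$ are within a factor $2$ of their leading terms. Let
$$\phi_\y(x)=\frac{2\,\partial_xg(x,\y)}M\Big(1-\frac{g(x,\y)}M\Big)\qquad\text{if }x\geq C_0U\text{ and }g(x,\y)\leq M,$$
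and let $\phi_\y(x)=0$ otherwise. This function is supported in $[0,2X]$ and has total variation $O(1/X)$. We define
$$S(\alpha)=\frac1{U^{s-1}}\sum_{\y\in[1,U]^{s-1}}\ \sum_{n\in\N}\phi_\y(n)W(n,\y)\,e(\alpha g(n,\y)).$$
Its frequencies are positive integers, and $d$ times each of them is a value of $h$.

\subsubsection{Large values}
We claim that there is $Y=\Delta^\ell X^{O(\rho)}\geq1$ such that, whenever $|S(\alpha)|>1/(10\Delta)$, some reduced fraction $a/q$ satisfies
\begin{equation}\label{major}
q\leq Y,\qquad|q\alpha-a|\leq Y/M.
\end{equation}
Expand $W(\cdot,\y)$ in the characters $e(rn/t)$ with $t\leq T$. The coefficients have total size at most $T^{s+2}$. By partial summation, there are $\y$, $r/t$ and an integer $X'\leq2X$ with
$$\Big|\sum_{n=1}^{X'}e\big(\alpha g(n,\y)+rn/t\big)\Big|\geq\frac XH,\qquad H=\Delta T^{s+3}.$$
For small $\rho$, (\ref{hyp}) gives $H\leq X^{1/J-2\rho}$. Hence $X'\geq\sqrt X$, and $H'=HX'/X$ satisfies $1\leq H'<(X')^{1/J-\rho}$. We apply Lemma \ref{weyl} with $\eta=\rho$ and multiply the resulting denominator by $t$. Since $(H')^\ell(X')^{-j}\ll H^\ell X^{-j}$ for $0\leq j\leq\ell$, we obtain a positive integer $q_1$ with
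$$q_1\leq Y_1,\qquad\norm{q_1\alpha b_j}\leq Y_1X^{-j}\quad(1\leq j\leq\ell),$$
where $Y_1=\Delta^\ell X^{O(\rho)}$ does not depend on $\alpha$.

The case $j=\ell$ gives $q_1\alpha=u/b_\ell+\xi$ with $u\in\Z$ and $|\xi|\leq Y_1/M$. By (\ref{coef}), for $1\leq j\leq\ell$,
$$\norm{ub_j/b_\ell}\leq Y_1X^{-j}+|b_j\xi|\ll Y_1/X.$$
For small $\rho$, the second condition in (\ref{hyp}) makes this less than $1/b_\ell$. Thus $b_\ell\mid ub_j$ for all $j\geq1$, and (\ref{content}) gives $b_\ell\mid ud_0$. It follows that $\norm{d_0q_1\alpha}\leq d_0Y_1/M$, which proves the claim with $Y=d_0Y_1$.

\subsubsection{Major arcs}
For small $\rho$ we have $Y=o(X)$, so $2Y^2<M$ and the arcs (\ref{major}) are disjoint. The arc about $0$ contains all $\alpha$ with $\norm\alpha\leq1/(4M)$. Off the arcs, (\ref{lower}) follows from the claim just proved.

Let $\alpha=a/q+\beta$ satisfy (\ref{major}). The function $\phi_\y(x)e(\beta g(x,\y))$ has total variation $O((1+M|\beta|)/X)$. Substituting $v=g(x,\y)/M$ shows that its integral is $I(\beta)+O(U/X)$, where
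$$I(\beta)=\int_0^12(1-v)e(M\beta v)\,dv,\qquad\re I(\beta)=\Big(\frac{\sin\pi M\beta}{\pi M\beta}\Big)^2,\qquad I(\beta)\ll\frac1{1+M|\beta|}.$$
Each term of $W(n,\y)e(ag(n,\y)/q)$ has period at most $Tq$ in $n$. Replacing it by its mean and using partial summation, we get
$$S(\alpha)=G(a/q)I(\beta)+O\Big(\frac{T^{s+2}(Y+U)}X\Big).$$
By (\ref{hyp}), the error is at most $1/(10\Delta)$ if $\rho$ is small. By Lemma \ref{split}, $G^+(a/q)\re I(\beta)$ is nonnegative, and it is at least $8/\pi^2>4/5$ when $\norm\alpha\leq1/(4M)$. The remaining term satisfies
$$G^-(a/q)I(\beta)\ll\frac{X^{-\rho\theta}q^{-\kappa}}{1+M|\beta|}.$$
Since $M\leq X^{\ell+1}$, (\ref{lower}) holds with $\gamma=\rho\theta/(2\ell+2)$. \qed

\section{Some Remarks on Squares and Lower Bounds}\label{remarks}

The essential use of smoothness is in Lemma \ref{localweight}. For $h(x)=x^2$ and $p\equiv3\pmod4$, the curve $x^2+x'^2=0$ has only the trivial point over $\F_p$, and no such weight exists. This is related to the theorem of Fan and Lott \cite{FL} that nonnegative cosine polynomials cannot give a power saving for squares. We have not been able to prove $D(x^2,N)\ll N^{7/8+\epsilon}$. By Krachun's construction \cite{Kr}, the exponent for squares cannot be as small as $3/4$.

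The term $m\ell$ in the definition of $J$ is there to keep the modulus $d$ small, so that the large coefficients of $g$ create no new major arcs. We do not expect it to reflect the truth.

We close with the question, raised in \cite{CLR} and discussed in \cite{DE}, of whether a two-dimensional GAP without nonzero squares can be substantially larger than $\sqrt N$. The familiar scarcity of squares modulo a product of many primes gives a gain exceeding every power of $\log N$, although not a power of $N$.

\begin{theorem}
For all large $N$ there is a two-dimensional symmetric GAP $A\subseteq[-N,N]$ that contains no nonzero square and satisfies
$$|A|\geq\sqrt N\exp\Big(\Big(\frac{\log2}2-o(1)\Big)\frac{\log N}{\log\log N}\Big).$$
\end{theorem}

\begin{proof}
Let $q$ be the product of the first $w$ odd primes, with $w$ maximal subject to $q^2\leq N$. By the prime number theorem, $q\gg\sqrt N/\log N$ and $w\sim\log N/(2\log\log N)$. Put $L=\lfloor2^w/(4w)\rfloor$, and choose $a\in[1,q]$ coprime to $q$ uniformly at random. For $x\neq0$, the probability that $ax$ is a square modulo $q$ is $2^{\omega((x,q))-w}\leq2^{-w}\tau(|x|)$. The sum of these probabilities over $0<|x|\leq L$ is at most $2^{1-w}L(1+\log L)<1$, so we can fix $a$ for which none of these events occurs.

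Let $A=\{xa+yq:|x|\leq L,\ |y|\leq(q-1)/2\}$. Since $2L<q$, this set has $(2L+1)q$ elements and lies in $(-q^2,q^2)$. A square in $A$ must have $x=0$. It is then divisible by $q$, hence by $q^2$, and so it is zero.
\end{proof}

\end{document}
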